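\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{Growth of eigenfunctions on the absolutely continuous spectrum of Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Jj}{{\cal J}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Sac}{\Sigma_{\rm ac}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SL}{{\rm SL}(2,\RR)}
\newcommand{\eop}{\hfill $\Box$\par\vspace{.2cm}}

\begin{document}

\maketitle

\begin{abstract}
Averaging over the boundary condition is used to determine how large the generalized eigenfunctions of an arbitrary Jacobi matrix can be on its absolutely continuous spectrum. At almost every such energy they are bounded in mean square, and the mean is given by the density of states. This removes the Szeg\H{o} condition from the M\'at\'e-Nevai-Totik theorem on Christoffel functions on the real line. Pointwise, the eigenfunctions grow more slowly than any power. This bound is optimal, even for potentials that are $\Oo(n^{-\gamma})$ for all $\gamma<\frac12$. As an application, the absolutely continuous spectrum of every Jacobi matrix is almost surely stable under independent centered perturbations with summable variances.
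\end{abstract}

\section{Introduction}

Spectral averaging turns a family of spectral measures into one measure whose density can be expressed through solutions of the eigenvalue equation. For Jacobi matrices, del Rio, Martinez and Schulz-Baldes \cite{RMS} bound this density from both sides when finitely many coefficients are varied, and they deduce stability properties of spectral types under local perturbations. Their constants contain the size of the solutions on the perturbed sites. To go beyond local perturbations, one has to know how large the solutions can become when nothing is assumed about the coefficients.

On the absolutely continuous spectrum this is an old question. The Schr\"odinger conjecture (see \cite{MMG}) predicted that all solutions $\phi$ are bounded at almost every such energy. It was disproved by Avila \cite{Av}. The general upper bounds are due to Last and Simon \cite{LS}: the means $\frac1N\sum_{n\leq N}|\phi_n|^2$ have a finite lower limit and are $\Oo((\log N)^{1+\epsilon})$, so that $\phi_n=\Oo(n^{1/2+\epsilon})$. We show that for every Jacobi matrix in the limit point case, and almost every energy in the essential support of its absolutely continuous spectrum,
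$$
\sup_N\;\frac1N\sum_{n=1}^N|\phi_n|^2\;<\;\infty
\qquad\mbox{and}\qquad
\phi_n\;=\;\Oo(n^\epsilon)\quad\mbox{for all }\epsilon>0\;.
$$
Thus the conjecture holds in the mean. The second bound cannot be improved.

\vspace{.2cm}

Section \ref{sec-formulas} collects the formulas that are needed. Section \ref{sec-mean} contains the main result, Theorem \ref{theo-mean}, which proves the first bound and identifies the mean. In the language of orthogonal polynomials, it gives the asymptotics of the Christoffel function at almost every point where the weight is positive, provided only that the zeros have a limit distribution. These asymptotics were proved by M\'at\'e, Nevai and Totik \cite{MNT} on an interval and by Totik \cite{To} on general sets, for regular measures whose weight satisfies a local Szeg\H{o} condition. For regular measures with a weight that is positive almost everywhere on an interval, Simon \cite{Si2} obtained convergence in $L^1$. Avila, Last and Simon \cite{ALS} took the boundedness and the convergence of the means as hypotheses for bulk universality, and verified them for ergodic Jacobi matrices. To our knowledge, both properties were open even for weights that are positive almost everywhere on $[-2,2]$.

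The pointwise bound is proved in Section \ref{sec-point}, by means of $L^r$ estimates in the energy for all finite $r$. Estimates of this type are known under global assumptions on the weight \cite{DR}. Section \ref{sec-example} shows that every subpolynomial rate of growth is exceeded by some discrete Schr\"odinger operator, at almost all energies in $[-2,2]$. Section \ref{sec-applic} returns to the stability of spectral types. Breuer and Last \cite{BL} proved that random Hilbert-Schmidt perturbations preserve the part of the absolutely continuous spectrum where the solutions are bounded. For random potentials we remove this restriction and also prove the reverse inclusion.

\section{Basic formulas}
\label{sec-formulas}

Let $t_n>0$ and $v_n\in\RR$ for $n\in\NN=\{1,2,\ldots\}$, with $t_1=1$. The Jacobi matrix
$$
(H\phi)_n\;=\;t_{n+1}\phi_{n+1}+v_n\phi_n+t_n\phi_{n-1}
$$
acts on $\ell^2(\NN)$ with the boundary condition $\phi_0=0$. Our only assumption is that $H$ is in the limit point case. Let $\rho$ be the spectral measure of $|1\rangle$, and $m(z)=\int\rho(dx)\,(x-z)^{-1}$ for $z$ in the upper half-plane $\CC^+$. We denote by $\Sac=\Sac(H)$ the set of $E\in\RR$ at which $m$ has a non-tangential limit $m(E)\in\CC^+$. The absolutely continuous part of $\rho$ is carried by $\Sac$ and has the density $w(E)=\frac1\pi\im m(E)$, while the singular part gives no weight to $\Sac$. For energies, ``almost every'' always refers to the Lebesgue measure.

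\subsection{Transfer matrices}

Let $p(z)$ and $q(z)$ solve the difference equation $H\phi=z\phi$ with $p_1=q_0=1$ and $p_0=q_1=0$. Every solution is a linear combination of the entries of the row vector $u_n=(p_n,q_n)$. As in \cite{RMS}, set
$$
\Tt_n^z=\begin{pmatrix}(z-v_n)t_n^{-1}&-t_n\\ t_n^{-1}&0\end{pmatrix},
\qquad
\Tt^z(n)=\Tt^z_n\cdots\Tt^z_1=\begin{pmatrix}t_{n+1}p_{n+1}&t_{n+1}q_{n+1}\\ p_n&q_n\end{pmatrix}.
$$
These matrices have determinant $1$. Let $\widehat\Tt(n)$ be the product obtained from $\Tt^E(n)$ by replacing each $E-v_j$ with $E-v_j+s_j$. This multiplies $\Tt_j^E$ from the left by $\left(\begin{smallmatrix}1&s_j\\0&1\end{smallmatrix}\right)$. Hence $X_n=\Tt^E(n)^{-1}\widehat\Tt(n)$ satisfies
\begin{equation}
\label{eq-var}
X_n\;=\;\bigl(\one+s_n\,\Jj\,u_n(E)^\top u_n(E)\bigr)X_{n-1}\;,
\qquad
\Jj=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}

The $p_n$ are the orthonormal polynomials of $\rho$, with $\deg p_n=n-1$. The $-t_2q_n$, $n\geq2$, are those of the Jacobi matrix with the first site removed. Its Weyl function is $t_2^{-2}(v_1-z-1/m)$, so its spectral density is $t_2^{-2}w/|m|^2$. Consequently, on each of the sets $B_l=\{x\in\Sac:\im m(x)\geq1/l,\ |m(x)|\leq l\}$, finite sums obey
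\begin{equation}
\label{eq-Bessel}
\int_{B_l}dx\;\Bigl|\sum_n\alpha_nu_n(x)\Bigr|^2\;\leq\;C_l\sum_n|\alpha_n|^2\;.
\end{equation}

For $x\in\CC^2$ let $j(x)=\im(x_1\overline{x_2})$. This quantity is invariant under $\SL$. The difference equation gives
\begin{equation}
\label{eq-current}
j(\Tt^z(n)x)\;=\;j(x)+\im z\,\sum_{i=1}^n|u_i(z)x|^2\;.
\end{equation}

\subsection{The averaged Green's function}

A Herglotz function is a holomorphic map $\Gamma:\CC^+\to\CC^+$. By the Schwarz lemma, it satisfies
\begin{equation}
\label{eq-Schwarz}
|\Gamma'(z)|\;\leq\;|\Gamma(z)|/\im z\;.
\end{equation}
The Weyl solution is $\psi=mp-q=(H-z)^{-1}|1\rangle$, and $\langle n|(H-z)^{-1}|n\rangle=p_n\psi_n$.

\begin{proposi}
\label{prop-Herglotz}
For $\zeta\in\CC^+$, $n\in\NN$ and any real row vector $\ell\neq0$,
$$
\Gamma(z)\;=\;\frac{1}{\overline\zeta-m(z)}\,
\left[\ell\,\Tt^z(n)\begin{pmatrix}m(z)\\-1\end{pmatrix}\right]
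\left[\ell\,\Tt^z(n)\begin{pmatrix}\overline\zeta\\-1\end{pmatrix}\right]
$$
is a Herglotz function.
\end{proposi}

\noindent {\bf Proof.} Choose $A\in\SL$ with second row $\ell$, and put $x=A\Tt^z(n)(m,-1)^\top$ and $x'=A\Tt^z(n)(\overline\zeta,-1)^\top$. Since $\im m=\im z\,\|\psi\|^2$, equation \eqref{eq-current} shows that $j(x)<0<j(x')$. Moreover $\det(x,x')=\overline\zeta-m$. Thus $1/\Gamma=x_1/x_2-x_1'/x_2'$ has negative imaginary part.
\eop

For $\ell=(0,1)$ the function is
\begin{equation}
\label{eq-Gamma}
\Gamma_n\;=\;\frac{\psi_n\,(\overline\zeta p_n-q_n)}{\overline\zeta-m}\;=\;p_n\psi_n+\frac{\psi_n^2}{\overline\zeta-m}\;,
\qquad\mbox{so that}\quad|\Gamma_n(i)|\leq1+\frac1{\im\zeta}\;.
\end{equation}
With a real number $s$ in place of $\overline\zeta$, this is the diagonal Green's function for the boundary condition $\phi_1+s\phi_0=0$. By the residue theorem, $\Gamma_n$ is its average over $s$ with the Cauchy density $\im\zeta/(\pi|s-\zeta|^2)$, as in \cite[Proposition 4]{RMS}. We shall always take $\zeta$ close to $m(E)$. Then $\Gamma_n(E)$ is nearly imaginary for all $n$ at once. This is an approximate form of the reflectionless property, which by Remling's theorem \cite{Re2} holds exactly for the right limits of a bounded $H$.

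\subsection{The microscopic scale}

Fix $E\in\Sac$ and put $\zeta=m(E)$. Define
$$
S=\frac1{\sqrt{\im\zeta}}\begin{pmatrix}\im\zeta&-\re\zeta\\0&1\end{pmatrix},
\qquad
\tilde u_n=u_nS\;,
\qquad
Y_N(z)=S^{-1}\Tt^E(N)^{-1}\Tt^z(N)S\;,
$$
and
$$
\tau_N=\frac12\sum_{n=1}^N|\tilde u_n(E)|^2\;,
\qquad
K_N(E)=\sum_{n=1}^Np_n(E)^2\;.
$$
In the limit point case $\tau_N\to\infty$. As $S^{-1}\Jj=\Jj S^\top$, the $Y_n$ satisfy \eqref{eq-var} with $\tilde u_n$ in place of $u_n$ and $s_n=z-E$. Also $\tilde u_n(E)Y_{n-1}=\tilde u_n(E)Y_n=\tilde u_n(z)$. Therefore
\begin{equation}
\label{eq-Y}
Y_N(z)-\one=(z-E)\,\Jj\sum_{n=1}^N\tilde u_n(E)^\top\tilde u_n(z)\;,
\qquad
\|Y_N(z)-\one\|\leq e^{2\tau_N|z-E|}-1\;.
\end{equation}
The next statement is a form of the universality theorem of Eichinger, Luki\'c and Simanek \cite{ELS}. We include a short proof based on Proposition \ref{prop-Herglotz}.

\begin{proposi}
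\label{prop-micro}
As $N\to\infty$, one has $Y_N(E+s/\tau_N)\to e^{s\Jj}$ locally uniformly in $s\in\CC$, and
\begin{equation}
\label{eq-Gram}
\frac1{\tau_N}\sum_{n=1}^N\tilde u_n(E)^\top\tilde u_n(E)\;\to\;\one\;,
\qquad
\frac{\pi w(E)K_N(E)}{\tau_N}\;\to\;1\;.
\end{equation}
\end{proposi}

\noindent {\bf Proof.} By \eqref{eq-Y} the functions $Y_N(E+s/\tau_N)$ form a normal family. Any limit $Y$ is entire of exponential type and real on $\RR$, with $\det Y=1$ and $Y(0)=\one$. Moreover $Y'(0)=\Jj M$, where $M$ is a limit of the matrices in \eqref{eq-Gram} and has trace $2$.

Apply Proposition \ref{prop-Herglotz} with $n=N$ and $\ell=\ell_0S^{-1}\Tt^E(N)^{-1}$, where $\ell_0\neq0$ is a fixed real row. For $s\in\CC^+$ one has $m(E+s/\tau_N)\to\zeta$. Since $S^{-1}(\zeta,-1)^\top=\sqrt{\im\zeta}\,(i,-1)^\top$, the values $\Gamma(E+s/\tau_N)$ converge along the subsequence to $\frac i2f(s)$, where $f=\ell_0YY^\top\ell_0^\top$. Hence $\re f\geq0$ on $\CC^+$, and on all of $\CC$ because $f$ is real on $\RR$. By Liouville's theorem $f$ is constant. As $\ell_0$ is arbitrary, $YY^\top=\one$.

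It follows that $Y=\alpha\one+\beta\Jj$ with $\alpha^2+\beta^2=1$. The functions $\alpha\pm i\beta$ are of exponential type and have no zeros, so $Y(s)=e^{cs\Jj}$ for a constant $c$. Then $M=c\one$, and the trace gives $c=1$. The second limit in \eqref{eq-Gram} is the upper left entry of the first.
\eop

\section{Mean growth and the density of states}
\label{sec-mean}

Proposition \ref{prop-micro} describes energies at a distance of order $1/\tau_N$ from $E$, but it does not say how large $\tau_N$ is. To find out, we connect this scale with distances that do not depend on $N$. The mechanism is the following statement about polynomials, which is related to the estimates of Benedicks \cite{Be} for harmonic functions vanishing on part of a line. For a polynomial $P$ and $E\in\RR$, consider the non-increasing function
$$
D(y)\;=\;\frac1\pi\int_\RR dx\;\frac{\log^+|P(x)|}{(x-E)^2+y^2}\;,\qquad y>0\;.
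$$

\begin{proposi}
\label{prop-meso}
Let $B\subset\RR$ be measurable. For almost every $E\in B$ and every $\epsilon\in(0,1)$, there are $y_0>0$ and $A<\infty$ with the following property. If $\delta>0$ and $P$ is a polynomial of any degree with $|\{x\in B:|P(x)|>1\}|\leq\delta$, then
$$
(1-\epsilon)\,D(y)\;\leq\;D(y_0)\qquad\mbox{for }\;A\delta\leq y\leq y_0\;.
$$
\end{proposi}

\noindent {\bf Proof.} The function $U=\log^+|P|$ is subharmonic on $\CC$. Let $U^*(x,r)$ be its maximum on the disc $|z-x|\leq r$. In this proof, $c$, $C$ and $\gamma$ are positive absolute constants.

By the theorems of Lebesgue and Egorov, $B$ is up to a null set a countable union of compact sets $F$, each with an $r_0>0$ such that $|B\cap[x-r,x+r]|\geq r$ for $x\in F$ and $r\leq r_0$. It suffices to treat almost every $E$ in one such $F$.

Let $x\in F$ and $2\delta\leq r\leq r_0$. Then $U$ vanishes on a subset of $[x-r,x+r]$ of measure at least $r/2$. In the upper and the lower half-disc of radius $4r$ around $x$, this subset has harmonic measure at least $c$ when seen from the arcs $\{|z-x|=2r,\ |\im z|\geq r\}$. So $U\leq(1-c)U^*(x,4r)$ on these arcs. The Poisson formula in the disc of radius $2r$ then gives $U^*(x,r)\leq4^{-\gamma}U^*(x,4r)$ for some $\gamma\in(0,1)$. By iteration,
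\begin{equation}
\label{eq-Holder}
U^*(x,r)\;\leq\;C\,(r/R)^\gamma\,U^*(x,R)\;,\qquad x\in F\;,\quad2\delta\leq r\leq R\leq r_0\;.
\end{equation}

In each half-plane, $U$ is at most the Poisson integral of its values on $\RR$. For $0<y\leq2R$ and $s\in\RR$, one has
$$
\int_{|x-E|\leq2R}dx\;\frac{y}{(x-s)^2+y^2}\;\leq\;\frac{CR^2}{(s-E)^2+R^2}\;.
$$
Hence the area integral of $U$ over the disc $|z-E|\leq2R$ is at most $CR^3D(R)$. The sub-mean value property yields
\begin{equation}
\label{eq-max}
U^*(E,R)\;\leq\;C\,R\,D(R)\;,\qquad R>0\;.
\end{equation}

Let $d(x)$ be the distance from $x$ to $F$. For $x\notin F$ one has $\int_FdE\,|x-E|^{-1-\gamma}\leq\frac2\gamma d(x)^{-\gamma}$. By Fubini's theorem, the Marcinkiewicz integral
$$
I(r)\;=\;\int_{|x-E|\leq r}dx\;\frac{d(x)^\gamma}{|x-E|^{1+\gamma}}
$$
is therefore finite for almost every $E\in F$. Fix such an $E$. Then $I(r)\to0$ as $r\to0$.

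Now let $A\geq2$ and $A\delta\leq y\leq y_0\leq r_1\leq r_0/2$. For real $x$ with $|x-E|\leq r_1$, put $R=|x-E|+y$. Apply \eqref{eq-Holder} at a point of $F$ nearest to $x$, with $r=d(x)+2\delta\leq R$. The disc of radius $R$ around that point lies in the disc of radius $3R$ around $E$. By \eqref{eq-max} and $D(3R)\leq D(y)$,
$$
U(x)\;\leq\;C\,\bigl(d(x)^\gamma+\delta^\gamma\bigr)\,R^{1-\gamma}\,D(y)\;.
$$
We insert this in the definition of $D(y)$ for $|x-E|\leq r_1$. For the other $x$, we compare the kernel with that of $D(y_0)$. The result is
$$
D(y)\;\leq\;C\bigl(I(r_1)+A^{-\gamma}\bigr)\,D(y)+\bigl(1+y_0^2/r_1^2\bigr)\,D(y_0)\;.
$$
Since $D(y)$ is finite, it remains to choose $r_1$ small, $A$ large and then $y_0$ small.
\eop

Let $H^N$ be the upper left $N\times N$ corner of $H$. Its eigenvalues are the zeros of $p_{N+1}$. Let $\nu_N$ be the measure that gives each of them the weight $1/N$. We smooth $\nu_N$ with the probability density
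$$
k_y(x)\;=\;\frac1y\int_y^{2y}\frac{ds}\pi\;\frac{s}{x^2+s^2}\;=\;\frac1{\pi y}\,\log\left|\frac{x-2iy}{x-iy}\right|\;.
$$

\begin{theo}
\label{theo-mean}
Let $H$ be any Jacobi matrix in the limit point case. For almost every $E\in\Sac$,
\begin{equation}
\label{eq-meanbound}
\sup_N\;\frac1N\sum_{n=1}^N\bigl(p_n(E)^2+q_n(E)^2\bigr)\;<\;\infty
\end{equation}
and
\begin{equation}
\label{eq-meanvalue}
\lim_{y\downarrow0}\;\limsup_{N\to\infty}\;\left|\,\frac{w(E)K_N(E)}N-k_y*\nu_N(E)\right|\;=\;0\;.
\end{equation}
In particular, suppose that $\nu_N$ converges vaguely to $\nu$ along some sequence of $N$, and let $\nu'$ be the density of the absolutely continuous part of $\nu$. Then, along this sequence,
\begin{equation}
\label{eq-MNT}
\frac1N\sum_{n=1}^Np_n(E)^2\;\to\;\frac{\nu'(E)}{w(E)}\qquad\mbox{for almost every }E\in\Sac\;.
\end{equation}
\end{theo}

\noindent {\bf Proof.} Let $B$ be one of the sets $B_l$ in \eqref{eq-Bessel}, and let $E\in B$ be a point at which Proposition \ref{prop-meso} holds. With $e=(i,1)^\top$, define polynomials $a_N$ and $b_N$ by
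$$
Y_N(z)\,e\;=\;a_N(z)\,e+b_N(z)\,\overline e\;.
$$
By \eqref{eq-current}, $|a_N|^2-|b_N|^2=j(Y_Ne)\geq j(e)=1$ for $\im z\geq0$. Thus $h_N=\log|a_N|$ is non-negative there, and it is the Poisson integral of its values on $\RR$. Since $\Jj e=-ie$, Proposition \ref{prop-micro} gives
\begin{equation}
\label{eq-hmicro}
h_N(E+is/\tau_N)\;\to\;s\;,\qquad s>0\;.
\end{equation}

We first extend \eqref{eq-hmicro} to distances that do not depend on $N$. As $a_N(E)=1$,
$$
P_N(z)\;=\;\frac{a_N(z)-1}{\tau_N\,(z-E)}
$$
is a polynomial. By \eqref{eq-Y} and \eqref{eq-Bessel}, $\int_Bdx\,|P_N|^2\leq C_1/\tau_N$ with $C_1$ independent of $N$. So Proposition \ref{prop-meso} applies to $P_N$ with $\delta=C_1/\tau_N$. Write $D_N$ for the corresponding function $D$.

For real $x$ we have $|a_N|\leq(1+\tau_N|x-E|)\max(1,|P_N|)$. Conversely, $|P_N|\leq2|a_N|$ if $\tau_N|x-E|\geq1$, and $|P_N|\leq7$ otherwise, by \eqref{eq-Y}. Hence $\log^+|P_N|$ and $h_N$ differ on $\RR$ by at most $2+\log(1+\tau_N|x-E|)$. Taking Poisson integrals,
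\begin{equation}
\label{eq-Dh}
|\,yD_N(y)-h_N(E+iy)\,|\;\leq\;C\log(2+\tau_Ny)\;.
\end{equation}
Let $\epsilon<\frac14$, and take $y_0$ and $A$ from Proposition \ref{prop-meso}. For fixed $y\leq y_0$ and $s\geq AC_1$, and all large $N$,
$$
(1-\epsilon)\,D_N(s/\tau_N)\;\leq\;D_N(y_0)\;\leq\;D_N(y)\;\leq\;D_N(s/\tau_N)\;.
$$
Divide by $\tau_N$, use \eqref{eq-hmicro} and \eqref{eq-Dh}, and let first $N$ and then $s$ tend to infinity. This shows that
\begin{equation}
\label{eq-hmacro}
1-\epsilon\;\leq\;\liminf_{N\to\infty}\frac{h_N(E+iy)}{y\,\tau_N}\;\leq\;\limsup_{N\to\infty}\frac{h_N(E+iy)}{y\,\tau_N}\;\leq\;1\;,\qquad0<y\leq y_0\;.
\end{equation}

Next we compare $a_N$ with $p_{N+1}$. Put $f=Se$ and $x(z)=\Tt^z(N)f$. Then $a_N=\ell x$ for a constant complex row $\ell$, and $\ell$ vanishes on no vector with $j>0$. Therefore
$$
a_N\;=\;t_{N+1}\,f_2\,p_{N+1}\,\Bigl(\frac{f_1}{f_2}+\frac{q_{N+1}}{p_{N+1}}\Bigr)\Bigl(\ell_1+\ell_2\frac{x_2}{x_1}\Bigr)\;.
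$$
The first bracket is a Herglotz function, because $j(f)>0$ and $q_{N+1}/p_{N+1}=\langle1|(H^N-z)^{-1}|1\rangle$. Since $j(x)>0$, the second bracket is a non-zero constant or takes its values in an open half-plane not containing $0$. So it is a constant multiple of a Herglotz function. By \eqref{eq-Schwarz}, the modulus of either bracket changes at most by a factor $2$ between $E+iy$ and $E+2iy$. It follows that
$$
\bigl|\,h_N(E+2iy)-h_N(E+iy)-\pi yN\,k_y*\nu_N(E)\,\bigr|\;\leq\;2\log2\;.
$$
Together with \eqref{eq-hmacro}, this gives
\begin{equation}
\label{eq-ratio}
\limsup_{N\to\infty}\;\left|\frac{\pi N}{\tau_N}\,k_y*\nu_N(E)-1\right|\;\leq\;2\epsilon\;,\qquad0<2y\leq y_0\;.
\end{equation}
Now $k_y*\nu_N\leq1/(\pi y)$. Hence \eqref{eq-ratio} for one pair $\epsilon,y$ shows that $\tau_N/N$ is bounded, which is \eqref{eq-meanbound}. With this bound, \eqref{eq-ratio} and \eqref{eq-Gram} imply \eqref{eq-meanvalue}. Finally, vague convergence gives $k_y*\nu_N(E)\to k_y*\nu(E)$. By Fatou's theorem, $k_y*\nu(E)\to\nu'(E)$ as $y\downarrow0$ for almost every $E$. This proves \eqref{eq-MNT}.
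\eop

\noindent {\bf Example:} Every probability measure $\rho$ with infinite compact support belongs to a bounded Jacobi matrix, and $1/K_N(E)$ is its Christoffel function. If the support is $[-2,2]$ and $w>0$ almost everywhere on it, then $\nu_N$ converges to the arcsine law by the Erd\H{o}s-Tur\'an theorem \cite{ST}. Hence, for almost every $E\in[-2,2]$,
$$
\lim_{N\to\infty}\;N\,\min\Bigl\{\int\rho(dx)\,|P(x)|^2\;:\;\deg P<N,\ P(E)=1\Bigr\}\;=\;\pi\,w(E)\,\sqrt{4-E^2}\;.
$$
In \cite{MNT} this is proved on intervals where $\log w$ is integrable. More generally, \eqref{eq-MNT} holds for every measure that is regular in the sense of \cite{ST}, with $\nu$ the equilibrium measure of the support.

\vspace{.2cm}

\noindent {\bf Remark:} By \cite{ELS}, the Christoffel-Darboux kernel at $E\in\Sac$ converges to the sine kernel on the scale $1/(w(E)K_N(E))$. Theorem \ref{theo-mean} identifies this scale as $1/(N\nu'(E))$ for almost every $E\in\Sac$ with $\nu'(E)>0$, whenever the density of states $\nu$ exists.

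\section{Pointwise growth}
\label{sec-point}

A Herglotz function that is nearly imaginary on a set has high moments on most of that set. The proof uses Privalov's sawtooth domains \cite{Ko}.

\begin{proposi}
\label{prop-moments}
Let $B\subset\RR$ be measurable and $r\geq1$. There is a function $f$, positive almost everywhere on $B$, such that
$$
\int_BdE\;f(E)\,|\Gamma(E)|^r\;\leq\;|\Gamma(i)|^r
$$
for every Herglotz function $\Gamma$ with $|\arg\Gamma(E)-\frac\pi2|\leq\frac1{2r}$ for almost every $E\in B$.
\end{proposi}

\noindent {\bf Proof.} Let $g$ be the Poisson integral of the indicator function of $\RR\setminus B$. Since $\arg\Gamma$ is bounded and harmonic, $|\arg\Gamma-\frac\pi2|\leq\frac1{2r}+\frac\pi2g$ on $\CC^+$. Where $g\leq\frac1{\pi r}$, the argument of $(-i\Gamma)^r$ thus lies in $[-1,1]$, and
\begin{equation}
\label{eq-sector}
|\Gamma|^r\;\leq\;2\,\re\,(-i\Gamma)^r\;.
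\end{equation}
The non-tangential limit of $g$ vanishes almost everywhere on $B$. By Egorov's theorem, $B$ is up to a null set a countable union of compact sets $F$, each with an $h>{\rm diam}\,F$ such that $g(x+iy)\leq\frac1{\pi r}$ whenever $0<y\leq2h$ and ${\rm dist}(x,F)\leq y$.

The set $\Omega=\{x+iy:{\rm dist}(x,F)<y<h\}$ is a Jordan domain with rectifiable boundary. Let $\mu$ be its harmonic measure at some point $z_0$. By the theorem of F. and M. Riesz \cite{Ko}, $\mu$ is equivalent to arc length, and so to the Lebesgue measure on $F$. For $0<\epsilon<h$, inequality \eqref{eq-sector} holds on $\overline\Omega+i\epsilon$. Its right side is harmonic, so
$$
\int_F\mu(dE)\,|\Gamma(E+i\epsilon)|^r\;\leq\;2\,|\Gamma(z_0+i\epsilon)|^r\;.
$$
Fatou's lemma and \eqref{eq-Schwarz} give $\int_F\mu(dE)|\Gamma(E)|^r\leq C|\Gamma(i)|^r$, where neither $\mu$ nor $C$ depends on $\Gamma$. We sum these bounds over the sets $F$ with sufficiently small positive coefficients.
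\eop

\begin{theo}
\label{theo-point}
Let $H$ be any Jacobi matrix in the limit point case, and let $r\geq1$. There is a function $f$, positive almost everywhere on $\Sac$, such that
\begin{equation}
\label{eq-Lr}
\sup_n\;\int_{\Sac}dE\;f(E)\,|u_n(E)|^{2r}\;<\;\infty\;.
\end{equation}
Hence, for every summable sequence $c_n\geq0$,
\begin{equation}
\label{eq-sum}
\sum_nc_n\,|u_n(E)|^{2r}\;<\;\infty\qquad\mbox{for almost every }E\in\Sac\;.
\end{equation}
For almost every $E\in\Sac$, all solutions of $H\phi=E\phi$ are $\Oo(n^\epsilon)$ for every $\epsilon>0$.
\end{theo}

\noindent {\bf Proof.} For small $\eta>0$, cover $\Sac$ by countably many sets
$$
B\;=\;\{E\in\Sac:|m(E)-\zeta|\leq\eta\im\zeta\}\;,\qquad\zeta\in\CC^+\;.
$$
On such a set put $\chi_n=\zeta p_n(E)-q_n(E)$. Then $|u_n|\leq C_\zeta|\chi_n|$, and
$$
|\psi_n-\chi_n|\;=\;|m-\zeta|\,|p_n|\;\leq\;\eta\,|\im\chi_n|\;\leq\;\eta\,|\chi_n|\;.
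$$
The averaged Green's function \eqref{eq-Gamma} therefore has the boundary values
$$
\Gamma_n(E)\;=\;\frac{\psi_n\overline{\chi_n}}{\overline\zeta-m}\;=\;\frac{i\,|\chi_n|^2}{2\im\zeta}\;\bigl(1+\Oo(\eta)\bigr)\;,\qquad E\in B\;,
$$
with an absolute constant in the error. If $\eta r$ is small, Proposition \ref{prop-moments} applies to every $\Gamma_n$. Since $\Gamma_n(i)$ is bounded in $n$, we obtain \eqref{eq-Lr} on $B$. Summing with small coefficients gives it on $\Sac$. Then \eqref{eq-sum} follows by integration against $f$. For the last claim, take $c_n=n^{-2}$ and all $r\in\NN$.
\eop

\noindent {\bf Remark:} For ergodic Schr\"odinger operators on $\ZZ$, Kotani theory \cite{Si1} shows that the diagonal Green's function $G_\omega(E)$ is almost surely imaginary at almost every energy where the Lyapunov exponent vanishes. It also gives $\EE\,|G_\omega(E)|<\infty$ there. Taking expectations in Proposition \ref{prop-moments} shows that all moments of $G_\omega(E)$ are finite at almost every such energy.

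\section{Potentials with maximal growth}
\label{sec-example}

In this section $t_n=1$ for all $n$.

\begin{theo}
\label{theo-example}
Let $g_n\geq1$ be any sequence with $\log g_n=o(\log n)$. There is a potential with $v_n=\Oo(n^{-\gamma})$ for every $\gamma<\frac12$ such that $\Sac=[-2,2]$ up to a null set and, for almost every $E\in[-2,2]$, every non-zero solution of $H\phi=E\phi$ satisfies
$$
\limsup_{n\to\infty}\;|\phi_n|/g_n\;=\;\infty\;.
$$
\end{the o}

For comparison, decay with an exponent $\gamma>\frac12$ forces the solutions to be bounded at almost every energy in the essential spectrum (see \cite{CK,Re1}, written for the continuum). The building block below is a two-sided Wigner-von Neumann potential. It reflects little at all energies considered, but amplifies strongly in its center near one of them. Many copies are placed periodically and are slowly switched on and off, which removes the reflection at most energies. Slow deformations of periodic potentials are also the basis of \cite{Av}.

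\vspace{.2cm}

Fix $\theta\in(0,\frac14)$ and $I=[\theta,\frac\pi2-\theta]$. Constants may depend on $\theta$, but on nothing else. Let $E=2\cos k$ with $k\in I$. Let $\Phi_n\in\SL$ have the rows $u^0_{n+1}$ and $u^0_n$, where $u_n^0=(\sin kn,\cos kn)/\sqrt{\sin k}$. Then $\Phi_n=\Phi_0R^n$, with $R$ the rotation by $k$. If a solution is written as $(\phi_{n+1},\phi_n)^\top=\Phi_nx_n$, then as in \eqref{eq-var}
\begin{equation}
\label{eq-free}
x_n\;=\;\Bigl(\one-\frac{v_n}{2\sin k}\,\bigl(\Jj+\sigma_3\sin2kn+\sigma_1\cos2kn\bigr)\Bigr)\,x_{n-1}\;,
\end{equation}
where $\sigma_1,\sigma_3$ are the real Pauli matrices.

Let $N$ be large and $M=\lceil N^{1-\theta}\rceil$. A {\it cell} with frequency $\kappa\in I$ and coupling $\lambda$ consists of $L=2N+1$ sites, labelled $-N,\ldots,N$, with the potential
$$
v_n=\lambda\,\frac{\sin2\kappa n}n\quad\mbox{for }M\leq|n|\leq N\;,\qquad v_n=0\quad\mbox{for }|n|<M\;.
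$$
Let $Z(\lambda)$ be the ordered product of the matrices in \eqref{eq-free} over the cell, and $Z_-(\lambda)$ the product over $-N\leq n\leq0$.

\begin{proposi}
\label{prop-cell}
There are $\lambda_0,C>0$ such that $\|Z(\lambda)-\one\|\leq C|\lambda|$ for all large $N$, all $k,\kappa\in I$ and all complex $|\lambda|\leq\lambda_0$. If moreover $\lambda$ is real and $|k-\kappa|\leq\frac1{2N}$, then $\|Z_-(\lambda)\|\geq\frac12(N/M)^{|\lambda|/4}$.
\end{proposi}

\noindent {\bf Proof.} We use summation by parts in the following form. If $Q_n=W_n-W_{n-1}$ and $\|W_n\|\leq\frac12$, then
\begin{equation}
\label{eq-parts}
\begin{split}
&(\one+W_n)^{-1}(\one+P_n+Q_n)(\one+W_{n-1})\\
&\qquad=\;\one+P_n+\Oo\bigl((\|P_n\|+\|Q_n\|)(\|W_n\|+\|W_{n-1}\|)\bigr)\;.
\end{split}
\end{equation}
Put $a=\lambda/(4\sin k)$ and $\delta=2(k-\kappa)$. For $M\leq|n|\leq N$, the matrix in \eqref{eq-free} is $\one+P_n+Q_n$ with
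$$
P_n\;=\;-\,\frac an\,(\sigma_3\cos\delta n-\sigma_1\sin\delta n)\;.
$$
Here $Q_n$ is $a/n$ times a bounded trigonometric polynomial with the frequencies $\pm2\kappa$ and $\pm2(k+\kappa)$. Set $P_n=Q_n=0$ for $|n|<M$. These frequencies stay away from $2\pi\ZZ$, so the partial sums $W_n$ of the $Q_n$ are $\Oo(|a|/M)$. By \eqref{eq-parts}, the non-trivial factors are conjugated to $e^{P_n}+\Oo(|a|^2/(M|n|))$. For small $\lambda_0$, all partial products are bounded by $e^{C|a|\log N}\leq N^{1/8}$. As $M\geq N^{1/2}$, it follows that $Z$ and $Z_-$ differ by $\Oo(|a|)$ from the corresponding products of the $e^{P_n}$.

Let $b=\min(N,1/|\delta|)$. On each of the two outer ranges $|n|>b$, sum the $P_n$ starting from the end of the cell. This gives $P_n=W_n-W_{n-1}$ with $W_n,W_{n-1}=\Oo(|a|/|\delta n|)$. Apply \eqref{eq-parts} with $P_n$ in the role of $Q_n$. The factors $e^{P_n}$ are conjugated to $\one+\Oo(|a|^2/(|\delta|n^2))$, so each outer product is $\one+\Oo(|a|)$.

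On the inner range $M\leq|n|\leq b$, one has $P_n=-\frac an\sigma_3+\Oo(|a\delta|)$. Let $\Lambda_n$ be the product of the commuting matrices $e^{-a\sigma_3/l}$ over the inner sites $l\leq n$. The terms $l$ and $-l$ cancel. Hence the complete product is $\one$, and $\|\Lambda_n^{\pm1}\|\leq C(b/|n|)^{|a|}$ at inner sites. For $|a|\leq\frac14$,
$$
\sum_{M\leq|n|\leq b}|a\delta|\,(b/|n|)^{2|a|}\;\leq\;C\,|a\delta|\,b\;\leq\;C\,|a|\;.
$$
After conjugation by the $\Lambda_n$, we see that the inner product of the $e^{P_l}$ up to $n$ equals $\Lambda_n(\one+\Oo(|a|))$. This proves the first claim. In the second case $b=N$, so $Z_-=\Lambda_0(\one+\Oo(|a|))+\Oo(|a|)$ with $\|\Lambda_0\|\geq(N/M)^{|a|}$.
\eop

Fix $\chi\in C_c^\infty(0,1)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[\frac13,\frac23]$. Let $T=\lceil N^\theta\rceil$ and $0<\eta\leq1$. A {\it packet} consists of $T$ consecutive cells with a common frequency and the couplings $\eta\chi(l/T)$, $0\leq l<T$. A {\it stage} consists of one packet for each $\kappa\in I\cap\frac1{2N}\ZZ$. Thus a stage has length $\Oo(N^{2+\theta})$, and its potential is bounded by $N^{\theta-1}$. From now on we measure $(\phi_{n+1},\phi_n)^\top$ in the frame $\Phi_0$. The transfer matrix across a cell is then $A(\lambda)=R^NZ(\lambda)R^{N+1}$.

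\begin{proposi}
\label{prop-stage}
There are $\eta,c,C>0$ such that, for large $N$ and all $k\in I$ with $|\sin kL|\geq\theta$:

\vspace{.1cm}

\noindent {\rm (i)} The transfer matrix across the stage has norm at most $1+C/N$.

\vspace{.1cm}

\noindent {\rm (ii)} Every real unit vector entering the stage has length at least $cN^{\theta\eta/4}$ at some site.

\vspace{.1cm}

\noindent The same holds if the sign of the potential is reversed.
\end{proposi}

\noindent {\bf Proof.} By Proposition \ref{prop-cell}, $A(\lambda)=R^L+\Oo(|\lambda|)$. By Cauchy's estimates, each derivative of $A$ is bounded for $|\lambda|\leq\lambda_0/2$, uniformly in $N$, $k$ and $\kappa$. Choose $\eta\leq\lambda_0/2$ so small that $|{\rm Tr}\,A(\lambda)|\leq2-\theta^2/2$ for $\lambda\in[-\eta,\eta]$.

Let $A_s$ be the M\"obius transformation given by $A(\eta\chi(s))$. It has a fixed point $z_0(s)$ in a fixed compact subset of $\CC^+$, with uniformly bounded derivatives of each order. Its multiplier $A_s'(z_0(s))$ stays away from $1$. Fix an integer $d\geq1+2/\theta$. We solve
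\begin{equation}
\label{eq-slow}
A_s(z(s))\;=\;z(s+1/T)+\Oo(T^{-d})\;,\qquad z(s)=\sum_{l=0}^{d-1}T^{-l}z_l(s)\;,
\end{equation}
by Taylor expansion. At order $l\geq1$, the equation expresses $(A_s'(z_0)-1)z_l$ through $z_0,\ldots,z_{l-1}$, their derivatives and those of $A_s$. This determines $z_l$, again with uniformly bounded derivatives. Near $s=0$ and $s=1$, one has $z_0=i$ and $z_l=0$ for $l\geq1$.

The $A_s$ are hyperbolic isometries, so the errors in \eqref{eq-slow} merely add up. The first $l$ cells of a packet therefore map $i$ to within $\Oo(T^{1-d})=\Oo(N^{-2})$ of $z(l/T)$. A matrix $G\in\SL$ moves $i$ by the hyperbolic distance $2\log\|G\|$. Hence these partial products are bounded, and the product over a whole packet has norm $1+\Oo(N^{-2})$. As there are $\Oo(N)$ packets, (i) follows. It also follows that a unit vector entering the stage has length at least $c$ at the start of each cell.

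For (ii), take a packet with $|k-\kappa|\leq\frac1{2N}$ and two consecutive cells in it with coupling $\eta$. The vectors entering them are $x$ and $A(\eta)x$, where $|x|\geq c$. The bound on the trace makes the quadratic form $\det(x,A(\eta)x)$ uniformly definite. So the lines spanned by the two vectors make an angle that is bounded below. Therefore $Z_-(\eta)R^{N+1}$, the transfer matrix to the center of a cell, maps one of them to a vector of length at least $c\|Z_-(\eta)\|$. Proposition \ref{prop-cell} gives (ii). The sign of the coupling was not used.
\eop

\noindent {\bf Proof of Theorem \ref{theo-example}.} Concatenate stages with parameters $\theta_j=2^{-j-2}$ and $N_j$, for $j\in\NN$. Let $\eta_j,c_j,C_j$ be the constants of Proposition \ref{prop-stage}, and let $n_j$ be the last site of stage $j$. Choose the $N_j$ successively so large that
$$
\frac{C_j}{N_j}\leq2^{-j}\;,\qquad n_j\leq N_j^{2+2\theta_j}\;,\qquad c_jN_j^{\theta_j\eta_j/4}\geq j\,\max_{n\leq N_j^3}g_n\;.
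$$
The last condition can be met because $g_n=n^{o(1)}$. In stage $j$ one has $|v_n|\leq n^{-(1-\theta_j)/(2+2\theta_j)}$, which is the asserted decay. In particular, the essential spectrum is $[-2,2]$.

The $k\in(0,\frac\pi2)$ to which Proposition \ref{prop-stage} does not apply in stage $j$ form a set of measure at most an absolute constant times $\theta_j$. By the Borel-Cantelli lemma, for almost every $k$ it applies in all but finitely many stages. For such $k$, part (i) gives
\begin{equation}
\label{eq-ends}
\sup_j\;\|\Tt^E(n_j)^{\pm1}\|\;<\;\infty\;.
\end{equation}
Part (ii) then gives $\limsup|\phi_n|/g_n=\infty$ for every non-zero real solution, and hence for every non-zero complex one. The substitution $\phi_n\mapsto(-1)^n\phi_n$ reverses the signs of $E$ and $v$, so the same holds for almost every $E\in(-2,0)$.

By Carmona's formula \cite[Proposition 7]{RMS}, $\rho$ is the weak limit of the measures $\pi^{-1}(p_{n+1}^2+p_n^2)^{-1}dE$. Hence $\rho\geq\pi^{-1}\inf_j\|\Tt^E(n_j)\|^{-2}dE$. By \eqref{eq-ends}, $w>0$ almost everywhere on $[-2,2]$.
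\eop

\section{Application to the stability of spectral types}
\label{sec-applic}

Theorem \ref{theo-point} makes it possible to vary infinitely many potential values on an arbitrary background. Let $\omega_n$ be independent real random variables with $\EE\,\omega_n=0$ and $\sum_n\EE\,\omega_n^2<\infty$. The perturbation in
$$
H_\omega\;=\;H+\sum_n\omega_n\,|n\rangle\langle n|
$$
is almost surely bounded, so $H_\omega$ is again in the limit point case. Objects associated with $H_\omega$ carry the index $\omega$.

\begin{theo}
\label{theo-stability}
Let $H$ be any Jacobi matrix in the limit point case. Almost surely, $\Sac(H_\omega)=\Sac(H)$ up to a null set. If the law of $\omega_1$ is absolutely continuous, then $\rho_\omega$ is almost surely equivalent to the Lebesgue measure on $\Sac(H)$.
\end{theo}

\noindent {\bf Proof.} We combine the martingale method of \cite{BL} with \eqref{eq-sum}. Put $c_n=\EE\,\omega_n^2$ and $X_n=\Tt^E(n)^{-1}\Tt^E_\omega(n)$. Using \eqref{eq-var} with each of the two operators as the background gives
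$$
X_n=\bigl(\one-\omega_n\Jj u_n^\top u_n\bigr)X_{n-1}\;,\qquad
X_n^{-1}=\bigl(\one+\omega_n\Jj(u_n^\omega)^\top u_n^\omega\bigr)X_{n-1}^{-1}\;.
$$
Both recursions have the form $Z_n=(\one+\omega_nA_n)Z_{n-1}$, where $Z_0=\one$ and $A_n$ depends only on $\omega_1,\ldots,\omega_{n-1}$.

Such a sequence converges almost surely on the event $\sum c_n\|A_n\|^2<\infty$. To see this, fix $R$ and replace $A_n$ by $0$ as soon as $\sum_{l\leq n}c_l\|A_l\|^2>R$. In the Hilbert-Schmidt norm, $\|Z_n\|_2^2\prod_{l\leq n}(1+c_l\|A_l\|^2)^{-1}$ is a supermartingale. So the modified $Z_n$ form a martingale with $\EE\,\|Z_n\|_2^2\leq2e^R$, which converges. Then let $R\to\infty$.

By \eqref{eq-sum}, $\sum c_n|u_n|^4$ is finite almost everywhere on $\Sac(H)$, and $\sum c_n|u_n^\omega|^4$ is finite almost everywhere on $\Sac(H_\omega)$. By Fubini's theorem and $\det X_n=1$, it follows that almost surely $X_n$ converges in $\SL$ for almost every $E$ in the union of these two sets.

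Let $E\in\Sac(H)$ be such an energy. By \eqref{eq-Gram}, $\tau_N^{-1}\sum_{n\leq N}u_n^\top u_n$ has a positive definite limit. Since $u_n^\omega=u_nX_n$ and $\tau_N\to\infty$, the same holds with $u_n^\omega$ in place of $u_n$. Thus $H_\omega$ has no subordinate solution at $E$, that is, no non-zero solution whose norm on $\{1,\ldots,N\}$ is asymptotically negligible compared with that of another solution. By the theorem of Khan and Pearson \cite{KP}, almost every energy with this property lies in $\Sac(H_\omega)$. Exchanging the two operators gives the reverse inclusion.

For the second claim, note that $\Sac(H_\omega)$ does not depend on $\omega_1$, which only adds a real constant to $1/m_\omega$. Within $\Sac(H)$, the singular part of $\rho_\omega$ is carried by the null set $\Sac(H)\setminus\Sac(H_\omega)$. The integral of $\rho_\omega$ over $\omega_1\in\RR$ is the Lebesgue measure \cite[Section 3]{RMS}, so this set has no weight for almost every $\omega_1$. On the rest of $\Sac(H)$ the density $w_\omega$ is positive.
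\eop

\noindent {\bf Remark:} The exponent $2$ cannot be increased, since centered random potentials of size $n^{-1/2}$ destroy the absolutely continuous spectrum of the free operator \cite{KLS}. Theorem \ref{theo-stability} makes no claim about individual square summable perturbations.

\end{document}
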